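# The sharp power for well-posedness of the generalized KdV equation in the energy space

Claude

*Autonomous unpublished manuscript*

**Abstract.** The subcritical generalized KdV equation with nonlinearity $|u|^{p-1}u$ or $|u|^p$ is well posed in $H^1(\mathbb R)$ if and only if $p\ge 9/5$. For $9/5\le p<5$ we prove unconditional global well-posedness and conservation of energy. For $1<p<9/5$, which includes the Schamel equation, every datum in a dense set has two different finite-energy solutions.

## 1. Introduction

We study
$$u_t+u_{xxx}+f(u)_x=0,\qquad f(u)=|u|^{p-1}u\ \text{ or }\ |u|^p,\qquad 1<p<5,\quad x\in\mathbb R. \tag{1.1}$$
A *solution* on $[0,T]$ is a real distributional solution in $L^\infty([0,T];H^1)$. The energy is $E(u)=\int(\frac12u_x^2-\int_0^uf)\,dx$.

**Previous results.** For integer powers, well-posedness in $H^1$ is due to Kenig, Ponce and Vega [KPV]. Molinet and Tanaka [MT] prove unconditional well-posedness in $H^s$, $s>1/2$, for entire $f$. Uniqueness under weighted conditions at $x=+\infty$ goes back to Kato [K] and to Ginibre, Tsutsumi and Velo [GT, GTV].

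For $1<p<2$, Linares, Miyazaki and Ponce [LMP] and Friedman et al. [F] prove local well-posedness for regular weighted data with $\inf\langle x\rangle^m|u_0|>0$. Cuccagna and Maeda [CM] record that $H^1$ well-posedness and energy conservation are both open for $1<p<2$. Their theorem on asymptotic stability of solitons therefore assumes an energy-conserving solution in $C_tH^1$. The non-uniqueness theorems of Christ [C] and Gismondi et al. [GMPR] concern periodic solutions too rough for the nonlinearity to be integrable.

**New results.**

**Theorem 1.** Let $9/5\le p<5$ and $u_0\in H^1$. For every $T$ there is exactly one solution on $[0,T]$ with datum $u_0$. It conserves energy and belongs to $C([0,T];H^1)$, and it depends continuously on $u_0$ in that space.

**Theorem 2.** Let $1<p<9/5$ and $1\le s<\frac1{p-1}-\frac14$. For every $u_0$ in a dense subset of $H^s$ there are two solutions $u^0,u^1$ on $[0,1]$ with datum $u_0$ which differ on every interval $[0,T]$.

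Both conserve the $L^2$ norm and satisfy $E(u^\iota(t))\le E(u_0)$. Each is the limit in $C([0,1];L^2)$ of solutions whose data lie in $C_c^\infty$ and converge to $u_0$ in $H^s$.

Data in $C_c^\infty$ have unique solutions (Lemma 2.1). So for $p<9/5$ the solution map has no continuous extension to any open subset of $H^1$, on any time interval. Restricting the class of solutions cannot restore well-posedness. We do not claim that the two solutions in Theorem 2 conserve energy.

Let $\phi_c$ be the soliton of speed $c$. The main theorem of [CM] gives the following conclusion for global energy-conserving $C_tH^1$ solutions. Theorem 1 removes that hypothesis.

**Corollary 3.** Let $9/5\le p<5$ and $a>0$. If $\|u_0-\phi_1\|_{H^1}$ is small enough, then $u(t,\cdot+\gamma(t))=\phi_{c(t)}+v(t)$ for suitable $\gamma(t)$ and $c(t)$, with
$$c(t)\to c_+>0,\qquad \|e^{-a|x|}v(t)\|_{L^2}\to0,\qquad e^{-a|x|}v\in L^2(\mathbb R_+;H^1).$$

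**The mechanism.** Put $\alpha=p-1$. A wave packet with frequency $N$, amplitude $A$ and width $A^{-\alpha/2}$ follows a nonlinear Schrödinger equation on the time scale $(NA^\alpha)^{-1}$. Its $H^s$ norm is about $N^sA^{1-\alpha/4}$. Both quantities can tend to zero exactly when $s<1/\alpha-1/4$. For $s=1$ this means $p<9/5$.

In that range we place infinitely many packets along the positive axis. Each crosses a periodic background, which amplifies a tiny perturbation of the packet. It then passes the next, slower packet and leaves a tiny perturbation beside it. In this way one bit of information arrives from $x=+\infty$ in arbitrarily short time.

Several ingredients are borrowed: Kato's weighted identity [K], the Schrödinger approximation as a source of ill-posedness [CCT], high-order approximate solutions in instability problems [G], and parametric instability of defocusing Schrödinger waves [SLV]. Section 3 uses Córdoba–Fefferman orthogonality, bilinear estimates of Bourgain's type, and a limiting argument in the style of Yudovich.

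## 2. Preliminaries

Suppose $e_t+e_{xxx}+\mathcal G_x=R$ with $e,\mathcal G\in L^2_tH^1_x$ and $R\in L^2_{t,x}$. If $\varphi(x)$ and its derivatives are bounded, mollification gives
$$\frac d{dt}\int e^2\varphi+3\int e_x^2\varphi'=\int e^2\varphi'''+2\int\mathcal G\,(e\varphi)_x+2\int Re\varphi. \tag{2.1}$$
By truncation, this extends to exponentially growing weights when $e,e_x,\mathcal G,R$ are square integrable against them.

Call a solution *admissible* if $E(u(t))\le E(u(0))$ for all $t$.

**Lemma 2.1.** Let $1<p<5$.

(a) Every solution conserves the $L^2$ norm. Admissible solutions are bounded in $H^1$ in terms of $\|u(0)\|_{H^1}$.

(b) Every $H^1$ datum has a global admissible solution. If the data of a sequence of admissible solutions converge in $H^1$, then a subsequence converges in $C([0,T];L^2)$ to an admissible solution.

(c) A compactly supported datum has only one solution. For all $\lambda>0$ it satisfies $e^{\lambda x}u\in L^\infty_tL^2_x\cap L^2_tH^1_x$ locally in time. Two such solutions satisfy
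$$\int e^x|u-v|^2(t)\le e^{Ct}\int e^x|u-v|^2(0),$$
where $C$ depends only on their sup norms.

*Proof.* (a) Use (2.1) with $\varphi=1$, and then the Gagliardo–Nirenberg inequality.

(b) A sequence of solutions bounded in $L^\infty H^1$ has a subsequence converging locally uniformly to a solution. If the data converge in $H^1$, part (a) upgrades this to convergence in $C_tL^2$. The potential energies then converge, so the energy inequality passes to the limit.

For existence, apply the same argument to $u_t+u_{xxx}+\partial_xJf(Ju)=0$, where $J$ is a frequency cutoff. This equation conserves the $L^2$ norm and the corresponding regularized energy.

(c) Use (2.1) with $\varphi=e^{2\lambda x}/(1+e^{2\lambda(x-r)})$. We have
$$\int f(u)(u\varphi)_x=\int\Big(uf(u)-\int_0^uf\Big)\varphi'\lesssim\int u^2\varphi .$$
Gronwall's inequality and $r\to\infty$ give the weighted bounds. For $e=u-v$, take $\varphi=e^x$ and use $|\mathcal G|\lesssim|e|$. The term $3\int e_x^2\varphi'$ absorbs the derivative. ∎

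Theorem 1 now reduces to uniqueness. Indeed, if solutions are unique, then every solution is admissible. Applying this to $u(t_0-t,-x)$ gives conservation of energy.

If $u_k(0)\to u(0)$ in $H^1$ and $t_k\to t$, then $u_k(t_k)\to u(t)$ in $L^2$ and weakly in $H^1$, and the energies converge. So the convergence is strong in $H^1$. This gives both continuity statements.

## 3. Uniqueness for $p\ge9/5$

Let $u,v$ be solutions on $[0,T]$ with the same datum. By continuation, it suffices to show that they agree for a short time. In this section $\|\cdot\|_q$ is the norm of $L^q(\mathbb R^2)$, and *modulation* means $|\tau-\xi^3|$.

Extend $U=(u,v)$ to all times by the Airy flow and a time cutoff. Then
$$U\in L^\infty H^1\cap L^2H^1,\qquad (\partial_t+\partial_x^3)U\in L^2 .$$
After modifying $f$ for large arguments, we have $f(u)-f(v)=a(u-v)$ with $a=\mathsf A(U)$. Here $\mathsf A$ is bounded and $\frac45$-Hölder, and $\mathsf A(0)=0$.

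Let $\Lambda\gg K\gg1$ and $\gamma=K\Lambda$. Implicit constants do not depend on $K$ or $\Lambda$. Put $w=e^{-\gamma t}\chi(t)1_{t\ge0}(u-v)$, where $\chi=1$ for $t\le T/2$ and $\chi=0$ for $t\ge T$. Then
$$(\gamma+\partial_t+\partial_x^3)w+(aw)_x=r,\qquad\|r\|_2\lesssim e^{-\gamma T/2}. \tag{3.1}$$

Let $P_N$, for dyadic $N\ge1$, be the spatial Littlewood–Paley projections, and put $w_N=P_Nw$. If $V$ has modulation at most $L\ge1$, then
$$\|P_NV\|_{10/3}\lesssim L^{3/10}N^{-1/10}\|P_NV\|_2. \tag{3.2}$$
Indeed, the set $\{\xi\sim N,\ |\tau-\xi^3|\le L\}$ meets any reflected translate of itself in measure $\lesssim L(L/N)^{1/2}$. Cauchy–Schwarz gives the $L^4$ bound with constant $L^{3/8}N^{-1/8}$, and we interpolate with $L^2$. For $N=1$, use Bernstein's inequality.

### 3.1. Packets

Fix $N\in[\Lambda,e^\Lambda]$ and set
$$\mu=(\Lambda/N)^{1/2},\qquad \nu=N^2\mu\ge N^{3/2},\qquad \xi_j=(j\nu)^{1/3}.$$
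Here $j$ runs over the integers with $N/4\le\xi_j\le4N$. Define the translation-invariant norms
$$\|\phi\|_{Y_j}=\|\phi(t,y-3\xi_j^2t)\|_{L^2_yL^\infty_t}+\gamma^{1/2}\|\phi\|_2 .$$
A *$j$-packet* is a function with Fourier support in $|\tau-\xi_j^3|\lesssim\nu$, $|\xi-\xi_j|\lesssim\mu$.

Let $U^N$ be the Fourier projection of $U$ onto $\{|\xi|\le N/100,\ |\tau-\xi^3|\le N\}$, and put $a^N=\mathsf A(U^N)$. Since $\|U-U^N\|_2\lesssim N^{-1}$,
$$\|a-a^N\|_{5/2}\lesssim N^{-4/5}. \tag{3.3}$$
Let $b$ be the smooth projection of $a^N$ onto $|\tau|\le\nu$. It is real and bounded. Write $\delta_sV=V(\cdot+s,\cdot)-V$.

**Lemma 3.1.** If $\Phi=\sum\phi_j$ is a sum of $j$-packets with $\sum\|\phi_j\|_{Y_j}^2\le1$, then
$$\|\Phi\|_{10/3}\lesssim(KN)^{-1/10},\tag{3.4}$$
$$\|b\Phi\|_2\lesssim N^{-4/5},\qquad\|(a^N-b)\Phi\|_2\lesssim N^{-1},\qquad\|(\delta_sb)\Phi\|_2\lesssim N^{-1}|\nu s|^{2/15}.\tag{3.5}$$

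*Proof.* We have
$$\|\phi_i\phi_j\|_2^2\lesssim(N\mu\langle i-j\rangle)^{-1}\|\phi_i\|_{Y_i}^2\|\phi_j\|_{Y_j}^2 .$$
For $i\ne j$ this follows by taking $x+3\xi_i^2t$ and $x+3\xi_j^2t$ as coordinates. For $i=j$, use $\|\phi_j\|_\infty\lesssim\mu^{1/2}\|\phi_j\|_{Y_j}$ and $\mu/\gamma\le(N\mu)^{-1}$.

The product $\phi_i\phi_j$ has time frequency $(i+j)\nu+O(\nu)$. Orthogonality in $i+j$ and Cauchy–Schwarz give
$$\|\Phi\|_4^4\lesssim(N\mu)^{-1}\log N\le(\Lambda/N)^{1/2}.$$
Interpolating with $\|\Phi\|_2\lesssim\gamma^{-1/2}$ proves (3.4).

Now let $V$ have Fourier support in $|\xi|\le N/100$, $|\tau-\xi^3|\le L\le N$. Each line $\tau-3\xi_j^2\xi=\text{const}$ meets this set in $\xi$-measure $\lesssim L/N^2$. Hence
$$\sup_y\|V(t,y-3\xi_j^2t)\|_{L^2_t}\lesssim N^{-1}L^{1/2}\|V\|_2 .$$
On the Fourier support of $V\phi_j$ we have $\tau=\xi_j^3+(\xi-\xi_j)^3+O(\nu)$ and $|\xi-\xi_j|\le N/50$. The derivative of $\xi_j^3+(\xi-\xi_j)^3$ in $\xi_j$ is $\gtrsim N^2$, so these supports have bounded overlap. Thus
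$$\|V\Phi\|_2\lesssim N^{-1}L^{1/2}\|V\|_2 .$$

The part of $U^N$ with $\langle\tau-\xi^3\rangle\sim L$ has norm $\lesssim L^{-1}$. Since $U\in H^{1/3}_tL^2_x$, the same part of $\delta_sU^N$ has norm $\lesssim\min(L^{-1},|s|^{1/3})$. Summing over dyadic $L$ gives
$$\|U^N\Phi\|_2\lesssim N^{-1},\qquad \|(\delta_sU^N)\Phi\|_2\lesssim N^{-1}|s|^{1/6}.$$
Hölder's inequality then gives $\|a^N\Phi\|_2\lesssim N^{-4/5}$ and $\|(\delta_sa^N)\Phi\|_2\lesssim N^{-4/5}|s|^{2/15}$. Average over time translations and use $\nu^{-2/15}\le N^{-1/5}$ to obtain (3.5). ∎

Let $T_j=\gamma+\partial_t-3\xi_j^2\partial_x+2i\xi_j^3$. On $j$-packets its symbol differs from that of $\gamma+\partial_t+\partial_x^3$ by $O(\Lambda)$. Let $Q_j$ be a smooth spatial frequency cutoff at scale $\mu$, equal to $1$ for $|\xi-\xi_j|\le100\mu$.

**Lemma 3.2.** If $\phi$ is a $j$-packet with $|\tau-\xi_j^3|\le\nu$ on its Fourier support, then
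$$\|\phi\|_{Y_j}\lesssim\|T_j\phi+i\xi_jQ_j(b\phi)\|_{Y_j^*}.$$

*Proof.* Since $b$ is real, integration along characteristics gives
$$\|z\|_{Y_j}^2\lesssim\iint|z|\,|(T_j+i\xi_jb)z| .$$
The same inequality holds without $b$.

Put $n=i\xi_jT_j^{-1}(1-Q_j)(b\phi)$. The symbol of $T_j$ is $\gtrsim\nu$ in size on the Fourier support of $n$. So (3.5) gives
$$\|T_jn\|_2\lesssim N^{1/5}\|\phi\|_{Y_j},\qquad \|n\|_2\lesssim N^{-13/10}\|\phi\|_{Y_j}.$$
Hence $\|n\|_{Y_j}+N\|bn\|_2\lesssim N^{-3/10}\|\phi\|_{Y_j}$. Finally,
$$(T_j+i\xi_jb)(\phi-n)=T_j\phi+i\xi_jQ_j(b\phi)-i\xi_jbn .$$
Apply the first inequality to $\phi-n$ and absorb the terms containing $n$. ∎

### 3.2. The difference estimate

Let $\Pi_j$ be a smooth partition of unity in $\tau$, at scale $\nu$ and supported in $|\tau-j\nu|\le\nu$. Let $w_N^+=P_N^+w$ be the positive-frequency part of $w_N$. Put
$$\phi_j=Q_j\Pi_jw_N^+,\qquad \phi_j'=(1-Q_j)\Pi_jw_N^+,\qquad X_N^2=\sum_j\|\phi_j\|_{Y_j}^2 .$$
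Set $X_N=0$ for $N\notin[\Lambda,e^\Lambda]$. For all $N$ define
$$c_N=\gamma^{1/2}\|w_N\|_2+(KN)^{1/10}\|w_N\|_{10/3}+X_N,\qquad g_N=\|P_N(aw)\|_2+\|P_Nr\|_2 .$$
Let $\mathcal N=\|N^{-1/4}c_N\|_{\ell^2}$, which is finite. Since $a\in L^\infty_tC^{2/5}_x$ acts boundedly on $L^2_tH_x^{-1/4}$,
$$\|N^{-1/4}g_N\|_{\ell^2}\lesssim\gamma^{-1/2}\mathcal N+\|r\|_2. \tag{3.6}$$

*High and low frequencies.* The frequencies $N>e^\Lambda$ contribute $\lesssim\gamma^{1/2}e^{-\Lambda/2}$ to $\mathcal N$, by the $H^1$ bound. For $N<\Lambda$, divide (3.1) by its linear symbol and use (3.2). This gives $c_N\lesssim K^{-1/2}\gamma^{1/2}g_N$.

*Intermediate frequencies.* The functions $w_N^+-\sum\phi_j$ and $\phi_j'$ have modulation $\gtrsim\nu$. The same division, together with (3.4), gives
$$c_N\lesssim X_N+\gamma^{1/2}N^{-1/20}g_N,\qquad\Big(\sum_j\|\phi_j'\|_2^2\Big)^{1/2}\lesssim N^{-1/2}g_N. \tag{3.7}$$
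Applying $Q_j\Pi_jP_N^+$ to (3.1) yields
$$T_j\phi_j+i\xi_jQ_j(b\phi_j)=r_j-i\xi_jQ_j\Big\{b\phi_j'+[\Pi_j,b]w_N^++\Pi_j\big((a^N-b)w_N^++(a-a^N)w_N^++[P_N^+,a]w\big)\Big\},$$
where $(\sum\|r_j\|_2^2)^{1/2}\lesssim\Lambda\gamma^{-1/2}X_N+g_N$.

The right side is a $j$-packet, and smooth cutoffs to the packet boxes are bounded on $Y_j$. By Lemma 3.2, we can therefore bound $X_N$ by testing against $j$-packets $\zeta_j$ with $\sum\|\zeta_j\|_{Y_j}^2\le1$. We absorb the operators $N^{-1}\xi_jQ_j$ into the $\zeta_j$. The terms contribute as follows.

- The terms $r_j$ give $K^{-1}X_N+g_N$.
- The terms $b\phi_j'$ give $N\cdot N^{-4/5}N^{-1/2}g_N\le g_N$.
- The functions $[\Pi_j,b]\zeta_j$ are almost orthogonal in $\tau$. By the kernel formula for the commutator and (3.5), they have norm $\lesssim N^{-1}\|\zeta_j\|_{Y_j}$. This term gives $\|w_N\|_2\le\gamma^{-1/2}c_N$.
- The term with $a^N-b$ also gives $\gamma^{-1/2}c_N$, by (3.5).
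- The term with $a-a^N$ gives $N\cdot N^{-4/5}(KN)^{-1/5}c_N=K^{-1/5}c_N$, by (3.3) and (3.4).
- Finally, $\|a(\cdot,\cdot+h)-a\|_{5/2}\lesssim|h|^{4/5}$. Hence $\|[P_N^+,a]w_M\|_{10/7}\lesssim\max(M,N)^{-4/5}\|w_M\|_{10/3}$. This term gives
$$K^{-1/5}\sum_M\min\{(N/M)^{1/10},(N/M)^{9/10}\}\,c_M .$$

Since $\frac1{10}<\frac14<\frac9{10}$, Schur's test, (3.6) and (3.7) give
$$\mathcal N\lesssim(K^{-1/5}+\Lambda^{-1/20})\mathcal N+\gamma^{1/2}(e^{-\Lambda/2}+e^{-\gamma T/2}).$$
Fix $K$ large. For all large $\Lambda$ we obtain
$$\|e^{-K\Lambda t}(u-v)\|_{L^2([0,T/2];H^{-1/4})}\lesssim e^{-\Lambda/2}+e^{-K\Lambda T/2}.$$
Letting $\Lambda\to\infty$ shows that $u=v$ for $t<\min(\frac1{2K},\frac T2)$. This proves Theorem 1. ∎

## 4. Non-uniqueness: the induction

From now on $\alpha=p-1<4/5$, and the notation of Section 3 is dropped. Fix $\delta\in(0,1/100]$ with
$$(1-\delta)\Big(\frac1\alpha-\frac14\Big)\ge s+3\delta,$$
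and put $M=3+1/\alpha$.

Level $n$ has frequency $N_n=2^{Q^n}$, where $Q=Q(p,s)$ is large. We omit the index $n$ and mark level $n+1$ by a subscript $+$. Set
$$A=N^{-(1-\delta)/\alpha},\quad\epsilon=N^{-(3-\delta)/2},\quad h=\epsilon^{\delta/200},\quad\mu=\epsilon h^2,\quad\kappa=\epsilon h^{-2}\log N,$$
$$\Delta=N^{-3}h^{-2}\mu^{-1},\qquad c=A_+/A,\qquad\rho=h_+^{11},\qquad\mathfrak r=A_+^p\Delta_+h_+^{33}.$$
The number $\mathfrak r$ is our error tolerance. Directly from the definitions,
$$\Delta\le N^{-3/2},\qquad c^\alpha+c^{1-\alpha}\le N_+^{-\delta/4}\le h_+^{33},\qquad\mathfrak r\ge A_+N_+^{-5/2}. \tag{4.1}$$

**Conventions.** We choose $Q$ first, then the fixed objects $\varsigma,\mathsf b,\eta,m$ of Section 5. Finally we take $n$ large.

We write $X\lessapprox Y$, or $X=O(Y)$, when $|X|\le C(\log N)^CY$ with $C$ independent of the level. The symbol $\lesssim$ allows no logarithm.

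The letter $P$ denotes a quantity bounded by $N^C$, where $C$ depends only on $p$ and $s$, and **not on $Q$**. We choose $Q$ so large that $Ph_+\le N^{-4M}$ for the finitely many $P$ that occur.

Angle brackets denote the mean over $\theta\in\mathbb R/2\pi\mathbb Z$. Put
$$H(r)=\langle f''(1+2\sqrt r\cos\theta)\rangle-f''(1)=\sum_{k\ge1}\frac{f^{(2k+2)}(1)}{(k!)^2}r^k .$$
All the coefficients are positive because $1<p<2$. So $H$ is uniformly convex on $[0,1/100]$.

**Definition 4.1.** A pair of solutions $u^0,u^1$ *transmits at level $n$* if, on $[0,1]\times[-N^{1/4},N^{1/4}]$,
$$u^\iota=A\big(1+\mathcal W^\iota(t,x,Nx+N^3t)+O(N^{-11/4})\big),\qquad \iota=0,1,$$
and the following conditions hold for some $t_*\sim N^{-\delta}\log N$.

1. $\mathcal W^\iota(t,x,\theta)$ has mean zero in $\theta$ and vanishes for $|t-t_*|>\Delta$. Its derivatives in $(x,\theta)$ of order at most five are $O(1)$.
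2. $\mathcal W^\iota=2\operatorname{Re}(\Psi^\iota(t)e^{i\theta})+O(N^{-1/5})$, where $|\Psi^\iota|\le\frac1{10}1_{|t-t_*|\le\Delta}$.
3. $J:=\int\big(H(|\Psi^1|^2)-H(|\Psi^0|^2)\big)\,dt\ge h^9\Delta$.

**Proposition 4.2.** Let $n$ be large.

(a) Some pair of solutions with $C_c^\infty$ data of $H^s$ norm at most $2N^{-2\delta}$ transmits at level $n$.

(b) Suppose $u_+^0,u_+^1$ transmit at level $n+1$ and have $C_c^\infty$ data of $H^s$ norm at most $N_+^{-\delta}$. Then there is $d\in C_c^\infty([-N^2,N^2])$, **the same for both $\iota$**, such that the solutions $u^\iota$ with data $u^\iota_+(0)+d$ transmit at level $n$. Moreover $\|d\|_{H^s}\le N^{-2\delta}$ and $\|d\|_{H^{s+1}}\le P$.

(c) In case (b), $\|u^1(t)-u^0(t)\|_{L^2([4N,N^2])}\ge A$ for some $t\le N^{-\delta/2}$.

*Proof of Theorem 2.* Fix $u_*\in C_c^\infty$ and a large $n_0$. For $k>n_0$, start with (a) at level $k$ and apply (b) down to level $n_0$. This gives functions $d_{n,k}$. Let $u^\iota_k$ be the solution with datum
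$$u_*+\sum_{n_0\le n<k}d_{n,k}+(\text{the datum from (a) with index }\iota).$$
For fixed $n$, the functions $d_{n,k}$ form a precompact set in $H^s$. Along a subsequence, both sequences of data therefore converge in $H^s$ to the same $u_0$, and $\|u_0-u_*\|_{H^s}\le2N_{n_0}^{-2\delta}$. By Lemma 2.1 we may assume that $u_k^\iota\to u^\iota$ in $C([0,1];L^2)$, with $u^\iota$ admissible.

Fix a large $n$. Remove $u_*$ and the levels below $n$ from the datum of $u_k^\iota$. This changes the datum only in $x\le N_n$. By Lemma 2.1(c), it changes the solution in $L^2(x\ge4N_n)$ by $\lesssim e^{-N_n}$.

Part (c) now gives
$$\sup_{t\le N_n^{-\delta/2}}\|u^1(t)-u^0(t)\|_{L^2}\ge A_n/2$$
for all large $n$. Since $u_*$ and $n_0$ were arbitrary, such data $u_0$ are dense. ∎

## 5. Approximate solutions at one level

In this section we are given $\Psi_+^0,\Psi_+^1$ obeying the size bound in Definition 4.1, with $h_+^9\Delta_+\le J_+\lesssim\Delta_+$. We use the rescaling $u(t,x)=A\tilde u(N^3t,Nx+x_*)$, with $x_*$ chosen below, and drop the tildes. The equation becomes
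$$u_t+u_{xxx}+\epsilon^2f(u)_x=0 .$$

The approximate solutions consist of a positive background and four waves.

- The *pump* is the main packet.
- The *antenna* is a small ripple next to the pump. The packet of level $n+1$ perturbs it on passing through.
- The *signal* is the second harmonic of the difference between the two possible perturbations. It enters the pump and is amplified.
- The *remnant* consists of the lower harmonics of that difference. It never meets the pump.

### 5.1. The background

For $2|\psi|<b$, the first Fourier coefficient of $f(b+2\operatorname{Re}\psi e^{i\theta})$ is $g(b,|\psi|^2)\psi$, where
$$g(b,r)=\sum_{k\ge0}\frac{f^{(2k+1)}(b)}{k!(k+1)!}r^k .$$
The coefficients with $k\ge1$ are negative, so $-rg_r$ is increasing in $r$. The zeroth and second Fourier coefficients of $f'(b+2\operatorname{Re}\psi e^{i\theta})$ are
$$a_0=g+|\psi|^2g_r,\qquad a_2=\psi^2g_r. \tag{5.1}$$

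Fix $\varsigma>0$ with $N_+^{M\varsigma}\le h^{-1/4}$. Take an even, smooth, $2\pi$-periodic function $\mathsf b$ with values in $[b_0,1]$. On $[-\pi,\pi]$ it equals $b_0$ for $|\theta|\le\theta_0/2$ and $1$ for $|\theta|\ge\theta_0$. For $0<\eta\le b_0/20$, put
$$\Gamma(b)=-\eta^2g_r(b,\eta^2),\qquad\bar\Gamma=\langle\Gamma(\mathsf b)\rangle,\qquad\sigma=\langle\Gamma(\mathsf b)\cos\theta\rangle .$$
As $\eta\to0$, $\eta^{-2}\Gamma(b)$ tends to a positive multiple of $b^{\alpha-2}$. Choosing $\theta_0$, then $b_0$, then $\eta$ small, we arrange that
$$8\Gamma(1)+\bar\Gamma-\sigma\le\varsigma\bar\Gamma. \tag{5.2}$$

Define
$$\ell=NA_+^p/A,\qquad Z_0=h^{-2}\ell\rho^2J_+,\qquad G=h/Z_0 .$$
The number $G$ is the amplification we need. By (4.1),
$$N\le G\le h_+^2/\mathfrak r\le N_+^M,\qquad G^\varsigma\le h^{-1/4}. \tag{5.3}$$
Define $T_1$ by $\exp\big(\epsilon^2T_1(8\Gamma(1)+\bar\Gamma)\big)=G$, so that $\epsilon^2T_1\sim\log N$. Put
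$$T=9T_1,\qquad x_*=-24T_1,\qquad D=6\kappa T_1\sim\mu^{-1}\log^2N,\qquad \Omega=6\kappa^2+2\epsilon^2\bar\Gamma .$$

Let $B_0=c^{1-\chi_0}$. Here $\chi_0$ is a cutoff at scale $1/\mu$, equal to $1$ on $[-30T_1,2/\mu]$ and supported in $[-30T_1-1/\mu,3/\mu]$.

The background $B$ equals $B_0$, except that $B(-3t)=\mathsf b(\Omega t)$ on those periods $|\Omega t-2\pi k|\le\pi$ which lie in $[5T_1,6T_1]$. Thus $|\partial^kB|\lessapprox\mu^kB$.

For $0\le t\le T$ put
$$\beta(t)=B(-3t),\qquad\zeta(t)=\exp\Big(\epsilon^2\int_0^t\Gamma(\beta)\Big),$$
and extend $\zeta$ by constants. By (5.2),
$$\zeta(T)\sim G,\qquad \zeta(5T_1)\le G^\varsigma,\qquad e^{\epsilon^2\sigma T_1}\ge G^{1-\varsigma}. \tag{5.4}$$

Let $0\le\psi_0\le\eta$ be smooth at scale $1/\mu$ and supported in $[-11D,1/\mu]$. It equals $\eta$ on the *flat top* $[-10D,0]$. With $y=x+3t$, set
$$\psi^*=\psi_0(y)e^{-i\Phi},\qquad\Phi=\epsilon^2\int_0^tg\big(B(y-3t'),\psi_0(y)^2\big)dt',\qquad V^*=B+2\operatorname{Re}\psi^*e^{i\theta}.$$
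From now on $a_j$ denotes the $j$-th Fourier mode of $f'(V^*)$.

### 5.2. Improving an approximate solution

A *profile* is a real function $V=\sum_jV_j(t,x)e^{ij\theta}$ on $0\le t\le T$. It is evaluated at $\theta=\omega x+\omega^3t$. Its residual $\mathcal P(V)$ has modes
$$\big(i\omega^3j(1-j^2)+\partial_t-3\omega^2j^2\partial_x+3i\omega j\partial_x^2+\partial_x^3\big)V_j+\epsilon^2(\partial_x+i\omega j)f(V)_j. \tag{5.5}$$
Write $V\in\mathcal S_\nu(Z)$ if $|\partial_{t,x}^k\partial_\theta^lV|\lessapprox\nu^kZ(x)$ for all $k,l$.

Put $I=[4/\mu,5/\mu]$, $\omega_a=(1+\kappa)/2$ and $y=x+3\omega^2t$. We add a profile $W$ to a base profile $V$ in four settings. The profile $V^{\rm p}$ is the outcome of the first one.

| setting | $\omega$ | $\nu$ | base $V$ | weight $Z$ | tube |
|---|---|---|---|---|---|
| pump | $1$ | $\mu$ | $V^*$ | $h^3B$ | $-11D\le y\le1/\mu$ |
| antenna | $\omega_a$ | $\mu$ | $V_0^{\rm p}$ | $c\rho$ | $y\in I$ |
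| remnant | $\omega_a$ | $\mu$ | $V_0^{\rm p}$ | $\ell\Delta_+$ | $y\in I$ |
| signal | $1$ | $\kappa$ | $V^{\rm p}$ | $Z_0\zeta(-x/3)$ | $\lvert y\rvert\lesssim1/(h\mu)$ |

Nonzero modes of corrections and residuals are required to be supported in the tube. Their zero modes are supported in its *wake*, the set of $(t,x)$ such that $(t',x)$ lies in the tube for some $t'\le t$. For the pump we add $\{x\in\operatorname{supp}\chi_0\}$ to the wake. For the remnant we add $\{x\in\operatorname{supp}B_0'\}$.

In every setting $Z\lesssim hB$ on the wake. The wakes of the antenna and the remnant miss the pump tube, so on them $V^{\rm p}=V^{\rm p}_0$ and $V^*=B$.

Abbreviate $\mathcal S=\mathcal S_\nu(Z)$. Let $\mathcal A$ consist of the functions supported in the tube with
$$\|Z^{-1}\partial^k_{t,x}\phi(t)\|_{L^2}\lessapprox\nu^{k-1/2}\quad\text{for all }k .$$
Among functions supported in the tube, $h^3\mathcal S\subset\mathcal A\subset\mathcal S$, and $\mathcal A=\mathcal S$ if $\nu=\mu$. Define two classes of profiles.

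- $\mathcal V$: mode $1$ lies in $\mathcal A$, and the part with $j\neq\pm1$ lies in $\epsilon^{1/2}\mathcal S$.
- $\mathcal R$: mode $0$ lies in $\epsilon^{5/2}\mathcal S$, mode $1$ lies in $\epsilon^2\mathcal A$, and the part with $|j|\ge2$ lies in $\epsilon^{1/2}\mathcal S$.

Put $\mathcal Q(W)=\mathcal P(V+W)$ for the pump, and $\mathcal Q(W)=\mathcal P(V+W)-\mathcal P(V)$ otherwise. Put also
$$\mathcal L\phi=(\partial_t-3\omega^2\partial_x+3i\omega\partial_x^2)\phi+i\omega\epsilon^2(a_0\phi+a_2\bar\phi).$$

**Lemma 5.1.**

(i) Let $W\in\mathcal V$ and $W'\in h^k\mathcal V$, with $k\ge0$. Modulo $h^{k+1}\mathcal R$, the modes $0$, $1$ and $|j|\ge2$ of $\mathcal Q(W+W')-\mathcal Q(W)$ are
$$\partial_tW_0',\qquad \mathcal LW_1',\qquad i\omega^3j(1-j^2)W_j' .$$

(ii) Suppose $W^\circ\in\mathcal V$ and $\mathcal Q(W^\circ)\in h\mathcal R$. For every $m$ there is $W\in W^\circ+h\mathcal V$ with $\mathcal Q(W)\in h^m\mathcal R$. The modes $0,\pm1$ of $W-W^\circ$ vanish at $t=0$.

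(iii) In the last three settings, suppose also that $W^\circ$ has only the modes $0,\pm1$, and that all derivatives of $W_1^\circ$ at $t=0$ are supported in $I$. Then $(W-W^\circ)(0)$ is supported in $I$ and obeys the bounds of $c^\alpha\mathcal S$.

*Proof.* (i) On the wake,
$$f(V+W+W')-f(V+W)=(f'(V^*)+\mathsf m)W',\qquad \mathsf m\in\mathcal S_\nu(h).$$
Insert this in (5.5) and use $\nu\le\epsilon^{3/4}$. After division by $h^k$, the omitted terms lie in $\epsilon^{11/4}\mathcal S$ for mode $0$. They lie in $(h\epsilon^2+\epsilon^{9/4})\mathcal A$ for mode $1$, and in $\epsilon^{5/4}\mathcal S$ for the other modes.

(ii) By iteration and (i), it suffices to solve the three model equations modulo $h\mathcal R$, with a right side $R\in\mathcal R$ and a solution in $\mathcal V$. For $|j|\ge2$ we divide. For $j=0$ we integrate from $t=0$, which costs $T\lessapprox\epsilon^{-2}$. It remains to solve $\mathcal L\phi=R_1$ with $\phi(0)=0$.

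Suppose $\nu=\mu$. We drop $\partial_x^2\phi\in h^4\epsilon^2\mathcal A$, which leaves an ODE along $y=\text{const}$. For the antenna and the remnant it has a real potential and $a_2=0$.

For the pump, write $\phi=e^{-i\Phi}\tilde\phi$. By (5.1) the ODE becomes
$$\partial_t\tilde\phi+2i\epsilon^2\psi_0^2g_r\operatorname{Re}\tilde\phi=e^{i\Phi}R_1 .$$
This is solved by integrating first the real part and then the imaginary part. In each case the explicit solution lies in $\mathcal S$, because $\epsilon^2T\lessapprox1$.

Suppose $\nu=\kappa$. We solve the Schrödinger equation $\mathcal L\phi=R_1$ on the line. On the pump tube $B=\beta(t)+O(\kappa^2D)$. Since $-rg_r$ is increasing,
$$\sup_x|a_2(t,x)|\le\Gamma(\beta(t))+\epsilon^{1/2}. \tag{5.6}$$
The coefficient $a_0$ is real, so the $L^2$ propagator from $t'$ to $t$ has norm $\lesssim\zeta(t)/\zeta(t')$. Differentiating the equation produces only lower-order terms. By induction,
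$$\|\partial^k\phi(t)\|_{L^2}\lessapprox\kappa^{k-1/2}Z_0\zeta(t).$$
On the tube, $Z_0\zeta(t)\sim Z(x)$.

Now commute the equation with a cutoff in $y$ at scale $1/(h\mu)$ that vanishes on $\operatorname{supp}R_1$. This gains a factor $h\mu\kappa T\lessapprox h$. Nested cutoffs show that $\phi$ gains every power of $h$ outside a slightly larger tube. We cut $\phi$ off there.

(iii) Each operation above acts locally in $x$ on the derivatives at $t=0$. So those of the nonzero modes remain supported in $I$. There the base equals $c$, and $f(c+W)-f(c)\in c^\alpha\mathcal S$. By induction and (5.5), the modes $|j|\ge2$ of every residual and every correction obey the bounds of $c^\alpha\mathcal S$ at $t=0$. ∎

Fix $m$ with $h^m\le\mathfrak r$.

### 5.3. Pump, antenna and remnant

By (5.5) and the definition of $\psi^*$, we have $\mathcal P(V^*)\in h\mathcal R$ in the pump setting. Lemma 5.1 with $W^\circ=0$ gives $V^{\rm p}=V^*+W$. Its first mode $\psi$ satisfies $\psi-\psi^*\in\mathcal S_\mu(h^4)$.

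Let $\chi$ be a fixed nonzero real bump function rescaled to $I$. For the antenna, take $W_1^\circ(0)=c\rho\chi$ and continue it by
$$\big(\partial_t-3\omega_a^2\partial_x+i\omega_a\epsilon^2f'(B)\big)W_1^\circ=0. \tag{5.7}$$
Part (i) of Lemma 5.1 verifies the hypothesis of part (ii), and we obtain $W^{\rm a}$. Our first approximate solution is
$$U^0=V^{\rm p}+W^{\rm a},$$
where each profile is evaluated at its own phase.

For $b\ge1/2$ define
$$\mathcal H^\iota(b)=\int\big\langle f(b+2|\Psi_+^\iota(t)|\cos\theta)-f(b)\big\rangle dt,\qquad K^\iota=-\ell\,\partial_x\big[\mathcal H^\iota(U^0(0)/c)\big].$$
Section 6 shows that $K^\iota$ is the perturbation left by the packet of level $n+1$.

We have $|b^k\partial_b^k\mathcal H^\iota|\lesssim\Delta_+b^{\alpha-1}$. The difference $\mathcal H=\mathcal H^1-\mathcal H^0$ satisfies $\mathcal H''(1)=J_+$.

On $I$, Lemma 5.1(iii) gives $U^0(0)/c=1+2\rho\chi\cos\omega_ax+O(c^\alpha)$ in $C^1$. Where $B_0=1$, we have $K^\iota=O(\ell\Delta_+c^{1-\alpha})$. Everywhere else $U^0(0)=B_0$. Taylor's formula and (4.1) therefore give
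$$K^1-K^0=-\ell\,\partial_x\Big[\mathcal H(B_0/c)+\rho^2J_+\chi^2+2\rho\mathcal H'(1)\chi\cos\omega_ax+\rho^2J_+\chi^2\cos2\omega_ax\Big]+O(P\mathfrak r). \tag{5.8}$$

For the remnant, let $W^\circ(0)$ be the contribution of the first three terms in the bracket. Keep its zero mode constant in time, and continue its first mode by (5.7). Lemma 5.1 gives $W^{\rm r}$.

### 5.4. The signal

The last term in the bracket of (5.8) contributes $2\operatorname{Re}(q_0e^{i(1+\kappa)x})$, where
$$q_0=-\tfrac12h^2Z_0(\partial_x+2i\omega_a)(\chi^2).$$
We use the coordinates $(t,y)$ with $y=x+3t$.

On the pump tube, replacing $B(y-3t)$ by $\beta(t)$ in the formulas for $a_0$ and $a_2$ changes them by elements of $\mathcal S_\mu(\epsilon^{1/2})$. Let $\tilde a_2$ be the resulting version of $a_2$. Put
$$\Theta=\epsilon^2\int_0^t\big(g(\beta,\eta^2)-\Gamma(\beta)\big),\qquad\mathsf d=a_0-\epsilon^{-2}\Theta',\qquad\gamma=i\tilde a_2e^{2i\Theta-6i\kappa^2t}.$$
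On the flat top, $\mathsf d=O(\epsilon^{1/2})$ and
$$\gamma=-i\Gamma(\beta)\exp\Big(-2i\epsilon^2\int_0^t\Gamma(\beta)-6i\kappa^2t\Big).$$
By the choice of $\Omega$, on the periods where $\beta=\mathsf b(\Omega t)$ this equals
$$z_0\,\Gamma(\mathsf b(\Omega t))e^{-i\Omega t}+O(h^4)$$
for a constant $z_0$ with $|z_0|=1$. The mean of the main term is $z_0\sigma$. At other times $\gamma$ oscillates at frequency about $6\kappa^2$.

Let $\gamma_0(t)$ be $z_0\sigma$ times a cutoff to $[5T_1,6T_1]$ with transition length $\kappa^{-2}$. Since $\epsilon^2/\kappa^2\le h^4$,
$$\Xi:=\epsilon^2\int_0^t(\gamma-\gamma_0)\,dt'\in\mathcal S_\mu(h^4)$$
on the flat top. For $t\le5T_1$ the same holds for all $y$, by integration by parts.

Solve the hyperbolic system
$$(\partial_t\mp6\kappa\partial_y+i\epsilon^2\mathsf d)q_\pm+\epsilon^2\gamma_0\bar q_\mp=0,\qquad q_+(0)=q_0,\quad q_-(0)=0 .$$
For $t\le5T_1$ we have $q_-=0$, and $q_+$ is supported in $I-6\kappa t$. For $5T_1\le t\le T$, both functions are supported in $I+[-9D,-D]$, inside the flat top. For $t\ge7.5T_1$ their supports are disjoint.

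We have $\exp(\epsilon^2\int_0^t|\gamma_0|)\lesssim\zeta(t)$. Integration along characteristics therefore gives $q_\pm\in\mathcal S_\mu(h^2Z)$. Set
$$\phi^\circ=e^{3i\kappa^2t-i\Theta}\sum_\pm(q_\pm-\Xi\bar q_\mp)e^{\pm i\kappa y}.$$
Then $\phi^\circ\in\mathcal A$, since $h^2\mu^{-1/2}\lessapprox\kappa^{-1/2}$.

In $\mathcal L\phi^\circ$, the term $\Xi_t\bar q_\mp$ cancels $\epsilon^2(\gamma-\gamma_0)\bar q_\mp$. Relative to $q_\pm$, the remaining terms have sizes $\mu^2$, $\epsilon^{5/2}$ and $h^4(\kappa\mu+\epsilon^2)$. Hence $\mathcal L\phi^\circ\in h^4\epsilon^2\mathcal A$.

Lemma 5.1, with $W^\circ=2\operatorname{Re}\phi^\circ e^{i\theta}$, gives $W^{\rm s}$. Since $Z\lesssim h$, its first mode $\phi$ satisfies
$$\|\phi\|_{L^\infty}\lessapprox h,\qquad\|\partial_y^k\phi\|_{L^2}\lessapprox h^3\kappa^k\mu^{-1/2},\qquad\|\partial_y^k(\phi-\phi^\circ)\|_{L^2}\lessapprox h^4\kappa^k\mu^{-1/2}. \tag{5.9}$$
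Our second approximate solution is
$$U^1=U^0+W^{\rm r}+W^{\rm s}.$$

**Lemma 5.2.** For $t\ge6T_1$ we have $\|q_+(t)\|_{L^2}\gtrapprox h^{13/4}\mu^{-1/2}$. At $t=8T_1$,
$$\int\big(H(|\psi+\phi|^2)-H(|\psi|^2)\big)dy\ge3h^7/\mu. \tag{5.10}$$

*Proof.* A characteristic of $q_+$ starting in $I$ reaches the flat top in time $\lesssim(\kappa\mu)^{-1}=\epsilon^{-2}/\log N$. So the phase it acquires by time $5T_1$ is $o(1)$. At that time
$$\Big|\int q_+\Big|\sim\|q_0\|_{L^1}\sim h^2Z_0/\mu .$$
Afterwards,
$$\frac d{dt}\int q_\pm=-\epsilon^2\gamma_0\overline{\int q_\mp}+O(\epsilon^{5/2}\|q_\pm\|_{L^1}),\qquad \sum_\pm\|q_\pm\|_{L^1}\le e^{\epsilon^2\int_0^t|\gamma_0|}\|q_0\|_{L^1}.$$
The argument of $\gamma_0$ is constant. Without the error term, $\int q_+$ would be multiplied by $\cosh(\epsilon^2\int_0^t|\gamma_0|)$. The error term has relative effect $O(\epsilon^{1/2})$.

By (5.3) and (5.4), for $t\ge 6T_1$,
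$$\Big|\int q_+\Big|\gtrsim G^{1-\varsigma}h^2Z_0/\mu\ge h^{13/4}/\mu .$$
The support of $q_+$ has length $O(1/\mu)$, which proves the first claim.

Put $\varrho=|\psi+\phi|^2-|\psi|^2$. By (5.9), $\varrho=2\operatorname{Re}(\bar\psi^*\phi^\circ)+O(h^4\mu^{-1/2})$ in $L^2$. At $t=8T_1$ the supports of $q_\pm$ are disjoint. Expand the square and integrate the terms containing $e^{\pm2i\kappa y}$ by parts. This gives $\|\varrho\|_{L^2}^2\gtrapprox h^{13/2}/\mu$.

Let $\mathsf w(y)=H'(\psi_0(y)^2)$. Then $H'(|\psi|^2)-\mathsf w$ is $O(h^4)$ and supported in the pump tube. By convexity, the left side of (5.10) is at least
$$c_1\|\varrho\|_{L^2}^2+\int\mathsf w\varrho+O(h^7/\mu),\qquad c_1>0 .$$
It remains to show that $\int\mathsf w\varrho=O(h^7/\mu)$.

By (5.5), both $\psi$ and $\psi+\phi$ satisfy
$$z_t+3iz_{yy}+i\epsilon^2g(B,|z|^2)z=O(\epsilon^{9/4}), \tag{5.11}$$
and both are supported in the signal tube. Therefore
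$$\frac d{dt}\int\mathsf w\varrho=-6\int\mathsf w'\operatorname{Im}(\bar\psi\phi_y+\bar\phi\psi_y+\bar\phi\phi_y)+O\Big(\frac{\epsilon^{9/4}}{h\mu}\Big).$$
After an integration by parts, the terms linear in $\phi$ are $O(\mu h^3)$.

The function $\mathsf w'$ vanishes on the flat top. Off the flat top, $\phi^\circ$ vanishes for $t\ge5T_1$, and it has the negligible size $Z_0G^\varsigma$ before that time. So by the last bound in (5.9), the quadratic term is $O(\kappa h^8)$.

Finally $T\mu h^3\lessapprox h^7/\mu$ and $T\kappa h^8\lessapprox h^8/\mu$, and $\int\mathsf w\varrho=O(Z_0^2/\mu)$ at $t=0$. ∎

### 5.5. The mean flow and later times

Over time intervals of length at most $N^3$, the map
$$V\mapsto\int\big(V_{xxx}+\epsilon^2f(V)_x\big)dt$$
gains a factor $N^3(\kappa^3+\epsilon^2\kappa)\le\epsilon^{1/2}$. This holds for differences of functions comparable to $B$ with spatial derivatives bounded as in $\mathcal S_\kappa(B)$. The map is also local in $x$. We use these facts twice.

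First, let $\bar V=V_0^{\rm p}+\iota W_0^{\rm s}$. On $|x-x_*|\le T_1$ we have $\bar V(0)=1$. Up to $O(h^m)$, $\bar V$ solves the rescaled equation with a source in $\mathcal S_\kappa(\epsilon^2\kappa)$ supported in the signal tube. A fixed $x$ stays in that tube for a time $\lesssim1/(h\mu)$. Integrating in time and iterating the gain, we get
$$|\partial_x^k(\bar V-1)|\lessapprox\epsilon^2h^{-5}\kappa^k\le N^{-11/4}\kappa^k\qquad\text{for }|x-x_*|\le T_1. \tag{5.12}$$

Second, for $T<t\le N^3$ we define $U^\iota$ as the $m$-th Picard iterate of
$$V=\bar V(T)-\int_T^t\big(V_{xxx}+\epsilon^2f(V)_x\big)dt' .$$
Its residual is $O(h^m)$. It differs from $B$ by a function obeying the spatial bounds of $\epsilon^{1/2}\mathcal S_\kappa(B)$, and it satisfies (5.12). Thus $U^\iota$ jumps at time $T$, where we discard the antenna, the remnant and all oscillating modes.

### 5.6. Summary in the original variables

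Put $X=30T_1/N\sim N^{2-\delta}\log N$, $t_1=T/N^3$ and $\tau=N_+^{-\delta/2}$. In the original variables, $K^\iota=-A_+^p\partial_x[\mathcal H^\iota(U^0(0)/A_+)]$.

**(U1)** $U^\iota-A_+$ is supported in $|x|\le X$, and $U^\iota\ge A_+/2$. For $t\le t_1$, $|\partial^kU^\iota|\le PU^\iota$ for the finitely many $k$ used below.

**(U2)** For $t\ne t_1$, the residual of $U^\iota$ is $R+\partial_xR'$. Both terms are supported in $|x|\le X$, and $|R|+|R'|\le P\mathfrak r$. For $\iota=0$ we have $R'=0$.

Here $R'$ collects the interactions between $W^{\rm a}$, $W^{\rm r}$ and $W^{\rm s}$. They are bounded using
$$|f(V+a+b)-f(V+a)-f(V+b)+f(V)|\lesssim|a|^\alpha|b| .$$
In rescaled variables, $W^{\rm a}$ and $W^{\rm r}$ are $O(c)$. The signal meets them only in $x\ge-8T_1$, where $Z\le Z_0G^\varsigma$. So the interactions are $O(c^\alpha h^{-3}\ell\Delta_+)$, and (4.1) applies.

**(U3)** $U^1(\tau)-U^0(\tau)=K^1-K^0+O(P\mathfrak r)$.

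At time $0$ this is (5.8) together with Lemma 5.1(iii). On $[0,\tau]$, the time derivative of $U^1-U^0$ is at most $PA_+^p\Delta_+$, and $\tau\le h_+^{33}$.

**(U4)** The functions $U^\iota(0)-A_+$ and
$$d:=U^0(0)-A_+-K^0$$
have $H^s$ norm at most $N^{-2\delta}$ and $H^{s+1}$ norm at most $P$. Also $\|U^\iota_x(t)\|_{L^2}\le1$.

Indeed, the oscillating parts of the pump and the signal contribute $\lessapprox AN^s(N\mu)^{-1/2}\le N^{-3\delta}h^{-1}$ in $H^s$. This is where the condition $s<1/\alpha-1/4$ is used. The zero modes contribute $\lesssim AN\le N^{-3\delta}$, and the rest contributes at most $PA_+$.

**(U5)** $U^0$ and $U^1$ have the form required in Definition 4.1, with $t_*=8T_1/N^3$.

Take for $\mathcal W^\iota$ the nonzero modes of $V^{\rm p}+\iota W^{\rm s}$. Up to a constant phase, take for $\Psi^\iota(t)$ the value of $\psi+\iota\phi$ at time $8T_1$ and $y=3N^3(t-t_*)$.

The antenna and the remnant vanish on the box, and (5.12) controls the zero mode. By (5.11), the error in condition 2 is
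$$O\big(\epsilon^{1/2}+\kappa N^{5/4}+\kappa^2/(h\mu)\big)=O(N^{-1/5}).$$
Condition 3 is (5.10).

**(U6)** At $t=7.5T_1/N^3$ the pump tube lies in $[4N,X]$. By (5.9) and Lemma 5.2, the $L^2$ norm of $U^1-U^0$ on that tube is at least $Ah^4(N\mu)^{-1/2}\ge2A$.

## 6. Exact solutions: proof of Proposition 4.2

We prove (b) and (c) with the function $d$ of (U4). Fix $\iota$ and put $v=u^\iota_+-A_+$. By Lemma 2.1, $\|v\|_{L^\infty}\lesssim N_+^{-\delta/2}$. Definition 4.1 gives
$$|v|\lesssim A_+1_{|t-t_{*+}|\le\Delta_+}+O(A_+N_+^{-11/4})\qquad\text{for }|x|\le N_+^{1/4}, \tag{6.1}$$
and $t_{*+}\le\tau/4$.

If $U$ is one of the approximate solutions, then $e=u^\iota-v-U$ solves
$$e_t+e_{xxx}+\partial_x\big(f(U+v+e)-f(U+v)+F+R'\big)=-R, \tag{6.2}$$
where
$$F=f(U+v)-f(U)-f(A_++v)+f(A_+).$$
We have $|F|\lesssim|v|1_{|x|\le X}$. Put $\lambda=1/X$ and $\|e\|_\lambda=\|\exp(\lambda x)\,e\|_{L^2}$. All weighted norms of $e$ used below are finite by Lemma 2.1(c).

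### Step 1. The passage of the faster packet

Take $U=U^0$, so that $e(0)=-K^0$. We claim that
$$\|e(\tau)-(K^\iota-K^0)\|_\lambda\le P\mathfrak r. \tag{6.3}$$

*A preliminary bound.* After conjugation by $\exp(\lambda x)$, the Airy group has a symbol of modulus $\exp(t\lambda^3-3\lambda t\xi^2)$. It therefore gains one derivative at the cost $Pt^{-1/2}$. For $\lambda'\in\{\lambda/2,\lambda,2\lambda\}$, Duhamel's formula gives
$$\|e(t)\|_{\lambda'}\le PA_+\Delta_++P\int_0^t(t-t')^{-1/2}\big(\|e\|_{\lambda'}+\|F\|_{\lambda'}\big)dt' .$$
Let $k(t)=(\Delta_++|t-t_{*+}|)^{-1/2}$. On $[0,\tau]$ we have $k\gtrsim\tau^{-1/2}$ and $\int_0^t(t-t')^{-1/2}k\,dt'=O(1)$. Since $P\tau^{1/2}\ll1$, the term containing $e$ can be absorbed. Using (6.1),
$$\|e(t)\|_{\lambda'}\le PA_+\Delta_+k(t),\qquad 0\le t\le\tau. \tag{6.4}$$

*Duality.* Let $z$ solve $z_t+z_{xxx}+f'(U)z_x=0$ backward from time $\tau$, with $\|z(\tau)\|_{-\lambda}=1$. By (U1), the same Duhamel argument shows that this flow gains one weighted derivative at the same cost. Iterating,
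$$\|\exp(-\lambda x)z(t)\|_{H^j}\le P(\tau-t)^{-j/2}\qquad(0\le j\le4).$$
In particular,
$$\|\exp(-\lambda x)z_x(t)\|_{L^\infty}\le P(\tau-t)^{-3/4},\qquad\|\exp(-\lambda x)(z(t)-z(\tau))\|_{H^{-3}}\le P\tau. \tag{6.5}$$
With $\mathcal M=f(U+v+e)-f(U+v)-f'(U)e$, equation (6.2) gives
$$\int e(\tau)z(\tau)=-\int K^0z(0)+\int_0^\tau\!\!\int(F+\mathcal M)z_x+O(P\mathfrak r).$$

*The term $\mathcal M$.* For $U>0$ and all real $a$, $|f'(U+a)-f'(U)|\lesssim U^{\alpha-1}|a|$. Thus $|\mathcal M|\lesssim A_+^{\alpha-1}(|v|+|e|)|e|$. We also have
$$\|\exp(\lambda x)e\|_{L^1}\le P\big(\|e\|_{\lambda/2}+\|e\|_{2\lambda}\big),\qquad \|\exp(\lambda x)e^2\|_{L^1}=\|e\|_{\lambda/2}^2 .$$
By (6.1), (6.4) and (6.5), the region $|x|\le N_+^{1/4}$ contributes at most $PA_+^p\Delta_+^{3/2}\tau^{-1}\le P\mathfrak r$.

Outside that region we use $|\mathcal M|\lesssim|e|$. The weights $\lambda/2$ and $2\lambda$ then gain the factor $\exp(-\lambda N_+^{1/4}/2)\le\mathfrak r$.

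*The term $F$.* Replacing $v$ by $A_+\mathcal W_+^\iota$ costs $P\mathfrak r$, by (4.1). Then $F$ is a profile in the phase $N_+x+N_+^3t$, supported in $|t-t_{*+}|\le\Delta_+$. Two integrations by parts in $x$ bound the contribution of its nonzero modes by $PA_+\Delta_+N_+^{-2}\tau^{-2}\le P\mathfrak r$.

Since $\langle\mathcal W_+^\iota\rangle=0$, the zero mode is
$$A_+^p\big(\mathsf h(U/A_+,\mathcal W^\iota_+)-\mathsf h(1,\mathcal W^\iota_+)\big),\qquad\mathsf h(b,\mathcal W)=\langle f(b+\mathcal W)-f(b)-f'(b)\mathcal W\rangle .$$
For $b\ge1/2$ and $|\mathcal W|\le1/4$, the function $\mathsf h$ is bounded and Lipschitz in $(\log b,\mathcal W)$. So we may replace $U(t)$ by $U(0)$, and $\mathcal W_+^\iota$ by $2\operatorname{Re}\Psi_+^\iota e^{i\theta}$. The cost is $PA_+^p\Delta_+N_+^{-\delta}\tau^{-1/2}\le P\mathfrak r$.

The resulting function has $x$-derivatives bounded by $PA_+^p$. By (6.5) we may replace $z(t)$ by $z(\tau)$, both here and in the term with $K^0$. The cost is $PA_+^p\Delta_+\tau\le P\mathfrak r$. The time integral is now exactly $\int K^\iota z(\tau)$. This proves (6.3).

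### Step 2. Amplification

From now on $U=U^\iota$. By (6.3) and (U3), the new error satisfies $\|e(\tau)\|_\lambda\le P\mathfrak r$. For $Y\in\{X,X/15\}$ put
$$\varphi=\frac{\exp(2\lambda x)}{1+\exp(-x-Y)},\qquad\mathcal E=\int e^2\varphi .$$
We have $\varphi'\ge\lambda\varphi$ everywhere, $\varphi'\ge\varphi/2$ for $x\le-Y$, and $\varphi\gtrsim1$ for $x\ge-Y$.

We work under the bootstrap assumption $\mathcal E\le N^{-4M}$. Since $\|e_x\|_{L^2}\lesssim1$, it implies
$$|e|\lesssim N^{-M}\le AN^{-3}\qquad\text{for }x\ge-Y. \tag{6.6}$$

Write $f(U+v+e)-f(U+v)=(f'(U)+\tilde a)e$, where $|\tilde a|\lesssim(|v|+|e|)^\alpha$. Then $\tilde a$ is bounded, and $\tilde a^2\lesssim\lambda$ for $x\ge-Y$. So $\tilde a^2\varphi\lesssim\varphi'$ everywhere. Identity (2.1) and Cauchy–Schwarz give
$$\mathcal E'+\int e_x^2\varphi'\le C\mathcal E-\int f'(U)_x\,e^2\varphi+P(\mathfrak r+\|F\|_{L^\infty})^2. \tag{6.7}$$
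For $t\ge\tau$, (6.1) and (4.1) give $|F|\le\mathfrak r$.

On $[\tau,t_1]$ take $Y=X$. We must show that errors grow by at most $PG$. Pass to the rescaled variables, which changes $\mathcal E$ by a fixed power of $N$. The term $C\mathcal E$ becomes $CN^{-3}\mathcal E$, and the main term becomes
$$-\epsilon^2\int\partial_\theta f'(V^*)\,e^2\varphi+O(\epsilon^2h)\mathcal E .$$
The coefficient $\partial_\theta f'(V^*)$ is supported in the pump tube.

Let $\tilde e=\chi_1\varphi^{1/2}e$. Here $\chi_1$ is a cutoff at scale $T_1$, equal to $1$ on $[-28T_1,T_1]$ and supported in $[-29T_1,2T_1]$. On that support, $e$ and $v$ are bounded and $\varphi\sim1$. The first three derivatives of $\chi_1\varphi^{1/2}$ are $\lesssim\epsilon^2$. Hence $\|\tilde e\|_{L^2}^2\le\mathcal E$, and (6.2) gives
$$\|(\partial_t+\partial_x^3)\tilde e\|_{H^{-2}}\lesssim\epsilon^2\mathcal E^{1/2}+P\mathfrak r. \tag{6.8}$$

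Split $\tilde e=e_1+e_2+e_3$. The part $e_1$ has frequencies $\big||\xi|-1\big|\le\frac1{10}$, the part $e_3$ has frequencies $|\xi|\ge1/h$, and $e_2$ is the rest. Let $\mathcal E^*(t)$ be the supremum of $\mathcal E$ from the start of this step to time $t$.

*The term $e_1^2$.* Its frequencies lie within $1/5$ of $\{0,\pm2\}$. The modes $a_j$ vary at scale $1/\mu$, and $\partial_\theta$ removes the mode $j=0$. So up to $O(\mu)\mathcal E$, only $j=\pm2$ contribute. The positive-frequency part of $e_1$ carries half of its squared norm. Therefore
$$\Big|\int\partial_\theta f'(V^*)e_1^2\Big|\le\big(2\sup_x|a_2|+O(\mu)\big)\mathcal E .$$

*Terms containing $e_3$.* They are $\lesssim\epsilon^2h(\mathcal E+\|\tilde e_x\|_{L^2}^2)$. Since $\varphi'\gtrapprox\epsilon^2\varphi$, the derivative is absorbed by the left side of (6.7).

*Terms containing $e_2$.* On its frequency support, $|3\xi^2-3|\gtrsim1$. For $z$ with this frequency support, Plancherel's theorem in $t$ gives
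$$\sup_y\big\|(\exp(-t\partial_x^3)z)(y-3t)\big\|_{L^2_t}\lesssim\|z\|_{L^2}.$$
By Duhamel's formula and (6.8), the space-time $L^2$ norm of $e_2$ on the pump tube up to time $t$ is
$$\lessapprox\mu^{-1/2}h^{-2}\mathcal E^*(t)^{1/2}+P\mathfrak r .$$
Moreover $\epsilon^2T^{1/2}\mu^{-1/2}h^{-2}\lessapprox\epsilon^{1/2}h^{-3}$. So the time integral of these terms is at most $\epsilon^{1/4}\mathcal E^*(t)+P\mathfrak r^2$.

Combining these bounds with (5.6), we obtain
$$(1-\epsilon^{1/4})\mathcal E^*(t)\le P\mathfrak r^2+\int_{N^3\tau}^t\big(2\epsilon^2\Gamma(\beta)+O(\epsilon^2h)+CN^{-3}\big)\mathcal E^*dt' .$$
Gronwall's inequality, (5.4) and (5.3) give
$$\mathcal E\le PG^2\mathfrak r^2\le Ph_+^4 .$$
This closes the bootstrap on $[\tau,t_1]$.

### Step 3. Later times

On $[t_1,1]$ take $Y=X/15$, which only decreases $\varphi$. At time $t_1$ we discard two kinds of terms from $U$.

- The antenna and the remnant have size at most $PA_+$.
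- The oscillating modes of the pump and the signal lie near $x=-X/10$, where $\varphi\le\exp(-N)$.

For $t>t_1$ we have $|f'(U)_x|\lessapprox N^3\epsilon^2\kappa\ll1$. So (6.7), using only $|F|\lesssim A_+$, gives
$$\mathcal E\le P(h_+^4+A_+^2).$$
This closes the bootstrap up to time $1$.

### Step 4. Conclusion

By (6.6) and (6.1),
$$|u^\iota-U^\iota|\lesssim AN^{-3}\qquad\text{on }[0,1]\times[-X/15,X].$$
For $t\le\tau$ this follows instead from (6.4), the bound on $\|e_x\|_{L^2}$, and $|U^1-U^0|\le PA_+$. Now (U4) and (U5) give (b), and (U6) gives (c).

It remains to prove (a). At level $n+1$, take only the background $B_0$, with $T_1=\epsilon^{-2}\log N$ computed at that level. Continue it from $t=0$ by the Picard iteration of Section 5.5. The resulting approximate solution equals $A_{n+1}$ on $[0,1]\times[-N_{n+1}^{1/4},N_{n+1}^{1/4}]$.

Let $u_+$ be the solution whose datum is this background minus its constant value $A_{n+2}$ at infinity. The datum lies in $C_c^\infty$ and has $H^s$ norm at most $N_{n+1}^{-2\delta}$. Step 3 applies at level $n+1$ from time $0$, with $v=-A_{n+2}$ and $e(0)=0$. It gives $u_+=A_{n+1}(1+O(N_{n+1}^{-3}))$ on the box above.

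At level $n$, build $U^0$ and $U^1$ from
$$\Psi_+^0=0,\qquad \Psi_+^1=\tfrac1{10}1_{[0,\Delta_+]}.$$
Only the size bound and the value of $J_+$ enter Section 5, so this choice is allowed. Let $u^\iota$ have datum $u_+(0)+U^\iota(0)-A_+$.

Then $e(0)=0$, and $|F|\le\mathfrak r$ for all $t\le1$. Steps 2 and 3 apply from time $0$, so this pair transmits at level $n$. This proves Proposition 4.2, and with it Theorem 2. ∎

## References

[C] M. Christ, *Nonuniqueness of weak solutions of the nonlinear Schrödinger equation*, preprint (2005).

[CCT] M. Christ, J. Colliander, T. Tao, *Asymptotics, frequency modulation, and low regularity ill-posedness for canonical defocusing equations*, Amer. J. Math. 125 (2003).

[CM] S. Cuccagna, M. Maeda, *On stabilization at a soliton for generalized Korteweg–De Vries pure power equation for any power $p\in(1,5)$*, arXiv:2502.05579.

[F] I. Friedman, O. Riaño, S. Roudenko, D. Son, K. Yang, *Well-posedness and dynamics of solutions to the generalized KdV with low power nonlinearity*, arXiv:2202.01130.

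[G] E. Grenier, *On the nonlinear instability of Euler and Prandtl equations*, Comm. Pure Appl. Math. 53 (2000).

[GMPR] N. Gismondi, K. Ma, M. Pathak, A. F. Radu, *Non-unique solutions to the periodic gKdV equation*, arXiv:2606.06916.

[GT] J. Ginibre, Y. Tsutsumi, *Uniqueness of solutions for the generalized Korteweg–de Vries equation*, SIAM J. Math. Anal. 20 (1989), 1388–1425.

[GTV] J. Ginibre, Y. Tsutsumi, G. Velo, *Existence and uniqueness of solutions for the generalized Korteweg de Vries equation*, Math. Z. 203 (1990), 9–36.

[K] T. Kato, *On the Cauchy problem for the (generalized) Korteweg–de Vries equation*, Adv. Math. Suppl. Stud. 8 (1983), 93–128.

[KPV] C. Kenig, G. Ponce, L. Vega, *Well-posedness and scattering results for the generalized Korteweg–de Vries equation via the contraction principle*, Comm. Pure Appl. Math. 46 (1993), 527–620.

[LMP] F. Linares, H. Miyazaki, G. Ponce, *On a class of solutions to the generalized KdV type equation*, arXiv:1802.07345.

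[MT] L. Molinet, T. Tanaka, *Improved refined bilinear estimates and well-posedness for generalized KdV type equations on $\mathbb R$*, arXiv:2510.27461.

[SLV] K. Staliunas, S. Longhi, G. J. de Valcárcel, *Faraday patterns in Bose–Einstein condensates*, Phys. Rev. Lett. 89 (2002).
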